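\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Hg}{\mathrm{Hg}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Hodge classes on abelian sixfolds]{Exceptional Hodge classes on abelian sixfolds via del Pezzo fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
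Let $A$ be a complex abelian fourfold whose endomorphism algebra is a quartic CM field $K$. There is a CM abelian surface $S$ such that $A\times S$ carries exceptional Hodge classes of codimension two. We show that they are algebraic if $K$ contains $\sqrt2$, $\sqrt5$ or $\sqrt3$ and the quaternion algebra attached to $A$ is split by the corresponding quartic cyclotomic field. For every such $K$, Galois over $\QQ$ or not, this gives the Hodge conjecture on infinitely many one-parameter families of sixfolds and on all their powers. The cycles come from a pencil of del Pezzo surfaces of degree two which is dominated by a product of three curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Abelian varieties of small dimension}

A Hodge class on a complex abelian variety is called exceptional if it is not a polynomial in divisor classes. Moonen and Zarhin \cite{MZ1}, \cite{MZ2} showed that up to dimension five all exceptional classes are accounted for by Weil classes on fourfolds with an action of an imaginary quadratic field. Markman \cite{Ma} proved that these are algebraic, as are the Weil classes on sixfolds of split Weil type. So the Hodge conjecture holds up to dimension five. It has since been proved for all abelian varieties of CM type (\cite{O1}, see the report \cite{Mi}). In \cite{O2} it is deduced for all powers of split Weil sixfolds, and of abelian varieties of dimension at most five with an action of an imaginary quadratic field.

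In dimension six there are exceptional classes of another kind, which move in families and need no imaginary quadratic field. They are the subject of this paper.

\subsection{Fourfolds with a quartic CM field}

Let $A$ be an abelian fourfold such that $K=\End(A)\otimes\QQ$ is a quartic CM field, and let $F\subset K$ be the real quadratic subfield. Then $H=H^1(A,\QQ)$ is a skew-hermitian plane over $K$. Its special unitary group is the group of elements of norm one in a quaternion algebra $D_A$ over $F$, which is ramified at exactly one real place. The determinant $\bigwedge^2_KH$ is isomorphic to a Hodge substructure of $H^2(S,\QQ)$ for a CM abelian surface $S$, which we call the \emph{reflex surface} of $A$ (see section 5.2). This gives a four-dimensional space of exceptional Hodge classes in
\[
{\textstyle\bigwedge^2_K}H\otimes H^2(S,\QQ)\subset H^4(A\times S,\QQ).
\]

When $K$ is cyclotomic and $A$ is the Prym variety of a cyclic covering, determinants of this sort can be studied with the cycles of Schoen \cite{Sc}. But most quartic CM fields are not Galois over $\QQ$. Such a field lies in no cyclotomic field and contains no imaginary quadratic field. As far as we know, for non-Galois $K$ there was no fourfold $A$ as above for which these classes were known to be algebraic.

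\subsection{The result}

We call $A$ \emph{admissible} if $F$ is one of the fields in the following table and $D_A\otimes_FE\cong M_2(E)$ for the corresponding field $E$.

\medskip
\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
$F$ & $\QQ(\sqrt2)$ & $\QQ(\sqrt5)$ & $\QQ(\sqrt3)$\\ \hline
$E$ & $\QQ(\zeta_8)$ & $\QQ(\zeta_{10})$ & $\QQ(\zeta_{12})$\\ \hline
\end{tabular}
\end{center}
\medskip

\noindent
There is no further condition on $K$. Each of the infinitely many quartic CM fields containing $F$ occurs for infinitely many one-parameter families of admissible fourfolds (Proposition \ref{examples}).

\bigskip
\noindent
{\bf Main Theorem.} {\em
\begin{enumerate}
\item Let $A$ be an admissible fourfold with reflex surface $S$. Then the Hodge conjecture holds for $A\times S$ and for all its powers.
\item The Hodge conjecture holds for every finite product whose factors are admissible fourfolds or abelian varieties of CM type.
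\end{enumerate}}
\bigskip

Part (2) uses the theorem of \cite{O1}. Part (1) uses neither \cite{O1} nor \cite{Ma}. We do not know how to remove the restrictions on $F$ and $D_A$, so the theorem does not cover all the sixfolds $A\times S$.

\subsection{Tensor products and del Pezzo surfaces}

The proof separates the modulus of $A$ from the field $K$. We construct an isomorphism of Hodge structures
\begin{equation}\label{factor}
H^{\oplus2}(-1)\cong V\otimes_EV'\otimes_EJ,
\end{equation}
where $V$, $V'$, $J$ have weight one. The factor $V$ moves with $A$ but does not depend on $K$. The factor $V'$ depends on $K$ and is of CM type, and $J$ is fixed. We have to show that \eqref{factor} is induced by an algebraic cycle.

Now $K$ plays no role in the formation of the right hand side, so we may deform $V$ and $V'$ independently. After adding a summand of rank one, they deform into pieces of the cohomology of cyclic coverings of the line defined by two quartic polynomials $f$ and $g$. The tensor product then lies in the third cohomology of the threefold
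\[
t^2=u\,\bigl(g(y)+u^mf(x)\bigr),\qquad m=4,5,6.
\]
The function $u$ fibres this threefold in del Pezzo surfaces of degree two, and the curves in the fibres provide the cycle.

Several ingredients are classical. Kanev \cite{K} described the intermediate Jacobians of del Pezzo fibrations by means of the lines in the fibres. The covering by a product of curves is in the manner of Shioda and Katsura \cite{SK}. Tensoring with a CM Hodge structure of rank one is van Geemen's half twist \cite{vG}. Changing the CM field over a fixed Shimura curve goes back to Shimura, see \cite[\S6]{De1}.

Section 2 collects two general facts on algebraic classes. In Section 3 we study the threefold, and in Section 4 we deduce the algebraicity of tensor product decompositions. Section 5 constructs $S$ and the isomorphism \eqref{factor}, Section 6 gives examples, and the Main Theorem is proved in Section 7.

\section{Algebraic classes}

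All varieties are complex, and cohomology and cycles have rational coefficients. A linear map between cohomology groups of smooth projective varieties is \emph{algebraic} if it is induced by a cycle on the product. An \emph{abelian Hodge structure} is a polarizable rational Hodge structure $V$ of type $\{(1,0),(0,1)\}$. We write $A_V$ for an abelian variety with $H^1(A_V)=V$. If a number field acts on $V$ and $\ve$ is one of its complex embeddings, $V_\ve\subset V_\CC$ is the corresponding eigenspace.

\subsection{Two groups}

Let $Z$ be an abelian variety. The unit circle acts on $H^{p,q}(Z)$ with weight $p-q$, and the Hodge group $\Hg(Z)$ is the smallest $\QQ$-subgroup of $\GL(H^1(Z))$ containing the image of the circle. It is connected and reductive. Its invariants in $H^*(Z^n)$, $n\geq1$, are the Hodge classes, and it is the stabilizer of these classes. By minimality, a Galois stable set of characters of $\Hg(Z)_\CC$ which are all trivial on the circle consists of the trivial character.

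Let $G(Z)\subset\GL(H^1(Z))$ be the stabilizer of all algebraic classes on all powers of $Z$. It contains $\Hg(Z)$, commutes with $\End(Z)$ and preserves every polarization. It is not assumed to be connected.

\begin{prop}\label{tannaka}
A class in $H^*(Z^n)$ is algebraic if and only if it is fixed by $G(Z)$. In particular the Hodge conjecture holds for all powers of $Z$ if and only if $G(Z)=\Hg(Z)$.
\end{prop}

This is well known. Homological and numerical equivalence agree on complex abelian varieties \cite{Li}, so by \cite{J} the motive of $Z$ generates a semisimple Tannakian category, and $G(Z)$ is the kernel of the Tate character of its Tannaka group. See \cite[Chapter 6]{An}. Note that algebraic maps between the cohomology groups of isogeny factors of powers of $Z$ are $G(Z)$-equivariant.

\subsection{Threefolds fibred in rational surfaces}

The next lemma is a case of the general Hodge conjecture for uniruled threefolds (\cite{BS}, \cite{St}). We include the short proof.

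\begin{lem}\label{coniveau}
Let a finite group $\Gamma$ act on a smooth projective threefold $X$. Suppose that $X/\Gamma$ has a dominant rational map to a curve whose general fibre is a rational surface. Then for any abelian variety $P$, every morphism of Hodge structures
\[
\phi:H^1(P)(-1)\lra H^3(X)^\Gamma\subset H^3(X)
\]
is algebraic.
\end{lem}

\begin{proof}
Choose a resolution $Y\ra X/\Gamma$ on which the rational map becomes a morphism $\pi$. The second cohomology of a rational surface is spanned by divisors. So there are a dense open subset $U$ of the base over which $\pi$ is smooth, a finite \'etale covering $U'\ra U$, and divisors $D_1,\dots,D_b$ on $Y'=\pi^{-1}(U)\times_UU'$ which give a basis of $H^2$ of each fibre. The fibres have no odd cohomology, so the Leray--Hirsch theorem gives
\[
H^3(Y')=\bigoplus_iH^1(U')\cup[D_i].
\]
These classes vanish outside the supports of the $D_i$. Pull-back by a finite \'etale covering is injective, hence $H^3(Y)$ restricts to zero on a dense open subset of $Y$. Since $H^3(X)^\Gamma=H^3(X/\Gamma)$, it follows that $H^3(X)^\Gamma$ vanishes on the complement of a divisor $\Sigma\subset X$.

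By \cite[Corollaire 8.2.8]{De2}, $H^3(X)^\Gamma$ is then contained in the image of the Gysin map $H^1(\widetilde\Sigma)(-1)\ra H^3(X)$, where $\widetilde\Sigma$ is a resolution of $\Sigma$. By semisimplicity $\phi$ lifts to a morphism of Hodge structures $H^1(P)\ra H^1(\widetilde\Sigma)$. A multiple of the latter is the pull-back by a morphism $\widetilde\Sigma\ra P$.
\end{proof}

\section{A pencil of del Pezzo surfaces}

\subsection{Three curves}

Let $N\in\{8,10,12\}$ and $m=N/2$. Let $\mu\subset\CC^*$ be the group of $N$-th roots of unity and $E=\QQ(\mu)$. For $k$ prime to $N$ let $\sigma_k$ be the embedding of $E$ which raises the elements of $\mu$ to the $k$-th power. Put $r=3,3,5$ for $N=8,10,12$, and
\[
\sigma=\sigma_1,\qquad\rho=\sigma_r.
\]
The four embeddings of $E$ are $\sigma,\rho,\bar\sigma,\bar\rho$.

\begin{defi}
Let $V$ be an abelian Hodge structure with an action of $E$, of rank $2$ or $3$ over $E$. We say that $V$ is \emph{of the first kind} if
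\[
\dim V^{1,0}_\sigma=0,\qquad\dim V^{1,0}_\rho=1,
\]
and \emph{of the second kind} if $\dim V^{1,0}_\sigma=1$ and $\dim V^{1,0}_\rho=0$.
\end{defi}

Let $f$ and $g$ be polynomials of degree four without multiple roots. Consider the smooth projective curves with affine equations
\[
C_f:\ a^N=f(x),\qquad C_g:\ b^N=g(y),\qquad C_0:\ z^N+w^N=1.
\]
An element $(\alpha_1,\dots,\alpha_4)\in\mu^4$ acts on them by multiplying $a,b,z,w$ by $\alpha_1,\dots,\alpha_4$ respectively.

Let $C$ be one of the curves and $\theta$ a character of $\mu^4$ whose values generate $E$. We denote by $H^1(C)[\theta]$ the rational Hodge substructure whose complexification is the sum of the eigenspaces for the characters $\ve\circ\theta$, where $\ve$ runs over the embeddings of $E$. The group ring acts on it through $\theta$, which makes it an $E$-vector space. We put
\[
V_f=H^1(C_f)[\alpha_1^{-1}],\qquad V'_g=H^1(C_g)[\alpha_2^{1-m}],\qquad J=H^1(C_0)[\alpha_3\alpha_4^{m-1}].
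\]
For $N=10$ the second character has order $5$, and its values still generate $E$.

\begin{lem}\label{types}
The Hodge structures $V_f$ and $V'_g$ have rank $3$ and are of the first and second kind respectively. The Hodge structure $J$ has rank $1$, and $J_\sigma$, $J_\rho$ are of type $(1,0)$.
\end{lem}

\begin{proof}
Let $0<k<N$ with $N\nmid4k$. The $\alpha_1^{-k}$-eigenspace of $H^1(C_f)$ is the cohomology of a rank one local system on the line with five singular points, so it has dimension $3$. Its holomorphic part has the basis $x^jdx/a^k$, $0\leq j<4k/N-1$. The same holds for $C_g$. For $k,l>0$ with $k+l<N$ the $\alpha_3^k\alpha_4^l$-eigenspace of $H^1(C_0)$ is spanned by the holomorphic form $z^{k-1}w^{l-N}dz$. The embedding $\sigma_k$, $k=1,r$, corresponds to the pair $(k,l)$ with $l=m-k$, since $k$ is odd. The lemma can now be read off from the table.

\medskip
\begin{center}
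\begin{tabular}{|c||c|c|c|}
\hline
$N$ & $8$ & $10$ & $12$\\ \hline\hline
$(4k/N,4l/N)$ for $\sigma$ & $(1/2,3/2)$ & $(2/5,8/5)$ & $(1/3,5/3)$\\ \hline
$(4k/N,4l/N)$ for $\rho$ & $(3/2,1/2)$ & $(6/5,4/5)$ & $(5/3,1/3)$\\ \hline
\end{tabular}
\end{center}
\end{proof}

We write $\bar J$ for $J$ with the complex conjugate action of $E$. Thus $\bar J_\sigma$ and $\bar J_\rho$ are of type $(0,1)$, and $\bar J\otimes_EJ\cong E(-1)$.

\subsection{The quotient threefold}

A tensor product over $E$ is always regarded as a direct summand of the tensor product over $\QQ$, namely the one on which the actions of $E$ on the factors agree. Put $X=C_f\times C_g\times C_0$.

\begin{prop}\label{threefold}
For any abelian variety $P$, every morphism of Hodge structures
\[
H^1(P)(-1)\lra V_f\otimes_EV'_g\otimes_EJ\subset H^3(X)
\]
is algebraic.
\end{prop}

\begin{proof}
Let $\Gamma\subset\mu^4$ be the subgroup defined by $\alpha_3/\alpha_1=(\alpha_4/\alpha_2)^{m+1}$. The product of our three characters is $(\alpha_3/\alpha_1)(\alpha_4/\alpha_2)^{m-1}$, which is trivial on $\Gamma$. Hence the tensor product lies in $H^3(X)^\Gamma$.

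We compute the function field of $X/\Gamma$. The subgroup $\{\alpha_1=\alpha_3,\ \alpha_2=\alpha_4\}$ of $\Gamma$ has the fixed field $\CC(x,y,p,q)$, where
\[
p=z/a,\qquad q=w/b,\qquad f(x)p^N+g(y)q^N=1.
\]
The quotient of $\Gamma$ by this subgroup is $\mu$, acting by $(p,q)\mapsto(\zeta^{m+1}p,\zeta q)$. The monomials
\[
u=p^2/q^2,\qquad t=p/q^{m+1}
\]
are invariant and generate a subgroup of index $N$ in the group of all monomials in $p,q$. So the function field of $X/\Gamma$ is $\CC(x,y,u,t)$, and
\[
t^2=uq^{-N}=u\,\bigl(g(y)+u^mf(x)\bigr).
\]

For $u\neq0$ the plane quartic $g(y)+u^mf(x)=0$ meets the line at infinity in four distinct points. A singular point must satisfy $f'(x)=g'(y)=0$. As the critical values of $f$ are nonzero, such a point exists for only finitely many $u$. Thus the general fibre of $u$ is birational to a double plane branched along a smooth quartic. This is a del Pezzo surface of degree two, hence rational, and Lemma \ref{coniveau} applies.
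\end{proof}

\section{Tensor products of abelian Hodge structures}

Let $V$ be of the first kind and $V'$ of the second kind. The Hodge structure $V\otimes_EV'\otimes_EJ$ has only the types $(2,1)$ and $(1,2)$, because $V_\sigma\otimes J_\sigma$ and $V'_\rho\otimes J_\rho$ are of type $(1,1)$. So it is isomorphic to $H^1(P)(-1)$ for an abelian variety $P$.

\begin{thm}\label{tensor}
Let $V$ be of the first kind and $V'$ of the second kind. Every isomorphism of Hodge structures
\[
H^1(P)(-1)\stackrel{\sim}{\lra}V\otimes_EV'\otimes_EJ\subset H^3(A_V\times A_{V'}\times A_J)
\]
is algebraic.
\end{thm}

\begin{proof}
Morphisms of abelian Hodge structures come from homomorphisms of abelian varieties. So the assertion depends only on $(V,V')$, and it passes to $E$-linear direct summands of $V$ and $V'$. Adding $\bar J$ to a Hodge structure of rank $2$ does not change its kind. We may therefore assume that $V$ and $V'$ have rank $3$.

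The assertion holds for $(V_f,V'_g)$. This follows from Proposition \ref{threefold}, since for a curve $C$ every morphism of Hodge structures from $H^1(C)$ to the first c<br>ohomology of an abelian variety is given by a divisor class on the product.

Fix $f_0$ and $g_0$. The intersection form on $V_{f_0}$ is the trace of a skew-hermitian form over $E$. Let $\BB$ be the space of Hodge structures of the first kind on the $E$-vector space $V_{f_0}$ which are polarized by this form. Such a structure is given by a positive line in the $\rho$-eigenspace, which has signature $(1,2)$. So $\BB$ is a complex $2$-ball. Define $\BB'$ in the same way from $V'_{g_0}$.

We claim that $V$ is isomorphic to a point of $\BB$. By averaging over $\mu$ we find a polarization of $V$ which is the trace of a skew-hermitian form. Its signatures are determined by the kind, so they agree with those of $V_{f_0}$. The ratio of the two determinants is therefore a totally positive element $c$ of the real subfield of $E$. Multiplying the form on $V$ by $c$ gives another polarization and changes the determinant by $c^3$. The determinants now agree modulo norms from $E$, and the two spaces are isometric by Landherr's theorem \cite{La}. This proves the claim. Likewise $V'$ is isomorphic to a point of $\BB'$.

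Choose lattices in the underlying rational vector spaces. The varieties $P\times A_V\times A_{V'}\times A_J$ then form a polarized family over $\BB\times\BB'$, and the tautological isomorphisms form a flat family of cohomology classes. The locus where this class is algebraic is a countable union of closed analytic subsets, because the relative Hilbert scheme has countably many components, each proper over the base.

On the other hand, consider the period maps $f\mapsto V_f$ and $g\mapsto V'_g$ near $f_0$ and $g_0$. They are the period maps of Deligne and Mostow for five points with weights $(\nu,\nu,\nu,\nu,2-4\nu)$, where $\nu=r/N$ and $\nu=(m-1)/N$ respectively. These weights lie in $(0,1)$ and have sum $2$. For such weights the period map from the moduli space of five points on the line to the ball is a local isomorphism \cite[Proposition 3.9]{DM}. Hence our locus contains a nonempty open set. By Baire's theorem one of the analytic subsets has an interior point, so it is all of $\BB\times\BB'$.
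\end{proof}

\section{Fourfolds with a quartic CM field}

\subsection{The quaternion algebra}

Let $K$ be a quartic CM field with real subfield $F$. By a \emph{quartic structure} over $K$ we mean an abelian Hodge structure $H$ of rank $2$ over $K$, polarized by the trace of a skew-hermitian form, such that the numbers $(\dim H_\tau^{1,0},\dim H^{1,0}_{\bar\tau})$ are $(1,1)$ over one real place $\infty_1$ of $F$ and $(2,0)$ over the other place $\infty_2$. If $A$ is a fourfold with $\End(A)\otimes\QQ=K$, then $H^1(A)$ is a quartic structure, since all other multiplicities force a larger endomorphism algebra (\cite[Theorem 5]{Sh}, see also \cite{MZ1}).

Let $H$ be a quartic structure. On $\End_K(H)$ we have the adjoint involution $e\mapsto e^*$ and the main involution $e\mapsto e'=\tr(e)-e$. They commute, and
\[
D=\{e\in\End_K(H)\ |\ e^*=e'\}
\]
is a quaternion algebra over $F$ with $D\otimes_FK=\End_K(H)$. Its group of elements of norm one is $\SU(H)$. Hence $D$ is split at $\infty_1$ and ramified at $\infty_2$. We regard $\UU(H)$, $\SU(H)$ and $T=\{t\in K^*\ |\ t\bar t=1\}$ as groups over $\QQ$.

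Let $I=(I_1,I_2)$ be the complex structure of $H_\RR$, decomposed according to the two places. We have $I^*=-I$. Since $I_1$ has trace zero, it lies in $D_{\infty_1}$, whereas $I_2$ is a scalar in $K_{\infty_2}$. There is a converse.

\begin{lem}\label{construct}
Let $D$ be a quaternion algebra over $F$, split at $\infty_1$ and ramified at $\infty_2$, and let $L/F$ be a quadratic CM extension which splits $D$. Let $I_1\in D_{\infty_1}$ and $I_2\in L_{\infty_2}$ have square $-1$. Then $I=(I_1,I_2)$ makes the simple $D\otimes_FL$-module a quartic structure over $L$ with quaternion algebra $D$.
\end{lem}

\begin{proof}
The multiplicities are clear. The involution $d\otimes l\mapsto d'\otimes\bar l$ of $D\otimes_FL\cong M_2(L)$ is the adjoint involution $*$ of a skew-hermitian form. Let $\psi$ be the trace of this form. As $I^*=-I$, the form $\psi(\cdot,I\cdot)$ is symmetric, and its adjoint involution is $e\mapsto I^{-1}e^*I$. At $\infty_1$ this is the tensor product of complex conjugation with transposition in $M_2(\RR)$, for a suitable basis. At $\infty_2$ it is the tensor product of complex conjugation with the conjugation of Hamilton's quaternions. Both involutions are positive, so $\psi(\cdot,I\cdot)$ is definite at each place. Multiplying the form by an element of $F$ with suitable signs, we get a polarization.
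\end{proof}

\begin{lem}\label{dichotomy}
For a quartic structure $H$, either $\Hg(A_H)$ is a torus, or $\Hg(A_H)=\UU(H)$ and $\End(A_H)\otimes\QQ=K$.
\end{lem}

\begin{proof}
The derived group of $\Hg(A_H)$ is a $\QQ$-subgroup of $\SU(H)$. If it is nontrivial, then by Galois conjugation it surjects onto both factors of $\SU(H)_\RR=\SL_2\times\SU(2)$. These are not isogenous over $\RR$, so it equals $\SU(H)$. The determinant maps the circle onto the factor of $T_\RR$ at $\infty_2$, which lies in no proper $\QQ$-subtorus. Hence $\Hg(A_H)=\UU(H)$, and the commutant of this group is $K$.
\end{proof}

\subsection{The reflex surface}

The embeddings $\tau$ of $K$ generate the character group of $T$, with the relations $\bar\tau=-\tau$. For a CM type $\{\tau,\tau'\}$ of $K$ put
\[
s_{\tau\tau'}=\tfrac12(\tau+\tau').
\]
These four elements form a Galois stable set. They generate the character group of a torus $\widetilde T$ with an isogeny $\pi:\widetilde T\ra T$ of degree two, and they are the weights of a four-dimensional rational representation of $\widetilde T$.

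Let $H$ be a quartic structure. The circle maps to $T$ by the determinant, with weights $0,0$ at $\infty_1$ and $\pm2$ at $\infty_2$. This map lifts to $\widetilde T$, and the $s_{\tau\tau'}$ have weights $\pm1$. Since $\widetilde T(\RR)$ is compact, the four-dimensional representation becomes an abelian Hodge structure. The \emph{reflex surface} $S$ is the corresponding CM abelian surface, defined up to isogeny. If $K$ is not biquadratic, $S$ is simple and has complex multiplication by the reflex field of $K$.

\begin{lem}\label{hodgegroup}
Let $\End(A)\otimes\QQ=K$ and $H=H^1(A)$. Then $G(S)=\widetilde T$ and
\[
\Hg(A\times S)=\{(e,t)\in\UU(H)\times\widetilde T\ |\ {\det}_K(e)=\pi(t)\}.
\]
\end{lem}

\begin{proof}
The group on the right contains the circle. It is connected, being an extension of $\widetilde T$ by $\SU(H)$, and it has the same dimension as $\UU(H)$. By Lemma \ref{dichotomy} its subgroup $\Hg(A\times S)$ surjects onto $\UU(H)$, so the two groups are equal. In particular $\Hg(S)=\widetilde T$. The group $G(S)$ commutes with $\End(S)$ and so preserves the four weight lines of $H^1(S)_\CC$. It also preserves a polarization, which pairs opposite weights. Hence it lies in a two-dimensional torus, which must be $\widetilde T$.
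\end{proof}

The group $\widetilde T$ acts on $H^2(S)_\CC$ with the weights $0,0$ and the four $\tau$. The lines $\bigwedge^2H_\tau\otimes H^2(S)_{-\tau}$ are fixed by $\Hg(A\times S)$. They span the complexification of the space of Hodge classes in section 1.2. The nonzero classes of this space are exceptional, since $\UU(H)\times\widetilde T$ fixes all divisor classes of $A\times S$ and has no invariants in it.

\subsection{The factorization}

Let $A$ be admissible and $H=H^1(A)$, with $D$ and $I_1$ as above. We identify $F$ with the real subfield of $E$ in such a way that $\sigma$ lies over $\infty_2$ and $\rho$ over $\infty_1$. As $E/\QQ$ is Galois, $E$ splits $D$ for either identification.

Let $V$ be the quartic structure over $E$ given by Lemma \ref{construct} for $D$, $I_1$ and the element $I_2\in E_{\infty_2}$ for which $V_\sigma$ has type $(0,1)$. It is of the first kind, and its isomorphism class depends only on the pair $(D,I_1)$.

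We call embeddings $\ve$ of $E$ and $\tau$ of $K$ \emph{compatible} if they agree on $F$. Compatible pairs correspond to the homomorphisms $E\otimes_FK\ra\CC$.

\begin{prop}\label{factorization}
There is an abelian Hodge structure $V'$ of the second kind, free of rank one over $E\otimes_FK$, with an $E\otimes_FK$-linear isomorphism of Hodge structures
\[
(H\otimes_FE)(-1)\cong V\otimes_EV'\otimes_EJ.
\]
In particular $A_{V'}$ is of CM type and $A_V$ is admissible.
\end{prop}

\begin{proof}
Let $R=\Hom_D(V,H)$. It is a module over $E\otimes_FK$. For each compatible pair, $V_\ve$ and $H_\tau$ are simple modules over the same factor $M_2(\CC)$ of $D_\CC$. So the eigenspace $R_{\ve\tau}$ is a line, and evaluation gives an isomorphism
\begin{equation}\label{evaluation}
V_\ve\otimes R_{\ve\tau}\stackrel{\sim}{\lra}H_\tau.
\end{equation}
At $\infty_1$ the circle acts on $V$ and $H$ through the same elements of $D_{\infty_1}$, and at $\infty_2$ it acts through scalars of $E$ and $K$. Hence $R$ is a Hodge substructure of $\Hom_\QQ(V,H)$. The two lines $R_{\rho\tau}$ have type $(0,0)$, and the two lines $R_{\sigma\tau}$ have types $(1,-1)$ and $(0,0)$. Therefore
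\[
V'=R\otimes_E\bar J
\]
is an abelian Hodge structure of the second kind.

Evaluation is an $F$-linear morphism of Hodge structures $V\otimes_ER\ra H$. By adjunction it gives an $E\otimes_FK$-linear morphism
\[
V\otimes_ER\lra\Hom_F(E,H)\cong H\otimes_FE,
\]
which is an isomorphism by \eqref{evaluation}. The required isomorphism follows, since $\bar J\otimes_EJ\cong E(-1)$.

Finally $V'$ and $J$ are of CM type and $H$ is not. So $V$ is not of CM type, and Lemma \ref{dichotomy} shows that $A_V$ is admissible, with endomorphism algebra $E$.
\end{proof}

\section{Examples}

\begin{prop}\label{examples}
Let $(F,E)$ be as in the table of section 1.3 and let $K$ be any quartic CM field containing $F$. There are infinitely many quaternion algebras $D$ over $F$, ramified at exactly one real place, which are split by both $K$ and $E$. For each of them there is a family of abelian fourfolds over the upper half plane whose members, with countably many exceptions, are admissible with field $K$ and quaternion algebra $D$.
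\end{prop}

\begin{proof}
By Chebotarev's theorem there are infinitely many primes $\mathfrak p$ of $F$ whose Frobenius element in $\mathrm{Gal}(KE/F)$ is complex conjugation. They are inert in $K$ and in $E$. So both fields split the algebra $D$ ramified exactly at $\mathfrak p$ and $\infty_2$. Apply Lemma \ref{construct} with $L=K$, letting $I_1$ run through a connected component of the set of square roots of $-1$ in $D_{\infty_1}\cong M_2(\RR)$. There are countably many $\QQ$-tori in the unitary group, and each contains only finitely many of the resulting complex structures. Lemma \ref{dichotomy} completes the proof.
\end{proof}

Write $F=\QQ(\sqrt d)$ and $K=F(\sqrt{-a})$ with $a$ totally positive. Then $K/\QQ$ is Galois only if the norm of $a$ is a square or $d$ times a square. For instance, let $d=5$ and $a=4+\sqrt5$, of norm $11$. Then $K$ is not Galois. The prime $2$ of $F$ is inert in $E$. It does not split in $K$, because $11$ is not a square in $\QQ_2$. So we can take for $D$ the algebra ramified at $2$ and at one real place.

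\section{Proof of the main theorem}

By Proposition \ref{tannaka}, part (1) of the Main Theorem is equivalent to the following statement.

\begin{thm}\label{partone}
If $A$ is admissible with reflex surface $S$, then $G(A\times S)=\Hg(A\times S)$.
\end{thm}

\begin{proof}
Let $V$ and $V'$ be as in section 5.3. Let $\gamma$ be the automorphism of $E$ with $\sigma\gamma=\rho$. It is nontrivial on $F$, so $\rho\gamma$ is $\sigma$ or $\bar\sigma$. Let $V''$ be $V'$ with the action of $E$ twisted so that $V''_\ve=V'_{\ve\gamma}$. Since $V'$ has rank $2$ and is of the second kind, $V''$ is of the first kind. Choose an abelian variety $P$ with
\begin{equation}\label{second}
H^1(P)(-1)\cong V''\otimes_EV'\otimes_EJ.
\end{equation}
Put
\[
Z=A\times S\times A_V\times A_{V'}\times A_J\times P,\qquad G=G(Z)_\CC.
\]
The group $G$ preserves all the eigenspaces considered so far. Let $d_\tau$, $c_\ve$, $v_{\ve\tau}$, $j_\ve$ be its characters on the lines $\bigwedge^2H_\tau$, $\bigwedge^2V_\ve$, $V'_{\ve\tau}$, $J_\ve$. It acts on $H$ through $\UU(H)$, and on $H^1(S)$ through $\widetilde T$ by Lemma \ref{hodgegroup}. So the $s_{\tau\tau'}$ are characters of $G$ as well. We write characters additively. We shall prove that
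\begin{equation}\label{goal}
d_\tau=s_{\tau\tau'}-s_{\bar\tau\tau'}\quad\text{on }G
\end{equation}
for every CM type $\{\tau,\tau'\}$ of $K$. Fix an embedding $\ve$ compatible with $\tau$. Then $\ve\gamma$ is compatible with $\tau'$.

\medskip
{\bf (1)} \emph{We have $d_\tau=v_{\ve\tau}-v_{\ve\bar\tau}$ on $G$.}

Since $H\otimes_FE\cong H^1(A^2)$, the isomorphism of Proposition \ref{factorization} is algebraic by Theorem \ref{tensor}. So there are isomorphisms of $G$-modules
\begin{equation}\label{modules}
H_\tau\cong V_\ve\otimes V'_{\ve\tau}\otimes J_\ve,\qquad H_{\bar\tau}\cong V_\ve\otimes V'_{\ve\bar\tau}\otimes J_\ve.
\end{equation}
The polarization identifies $H_{\bar\tau}$ with the dual of $H_\tau$, which is the twist of $H_\tau$ by $-d_\tau$. Thus $H_\tau$ is isomorphic to its twist by $\eta=v_{\ve\tau}-v_{\ve\bar\tau}-d_\tau$. Consequently $\eta$ is trivial on each element of $G$ with nonzero trace on $H_\tau$. The derived group of $\Hg(Z)_\CC$ lies in the kernel of $\eta$ and surjects onto $\SL(H_\tau)$. Every coset of it in $G$ therefore contains an element with nonzero trace, and $\eta$ is trivial.

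\medskip
{\bf (2)} \emph{We have $v_{\ve\gamma,\tau'}+v_{\ve\tau}+j_\ve=s_{\tau\tau'}$ on $\Hg(Z)_\CC$.}

Taking determinants in \eqref{modules} gives $d_\tau=c_\ve+2v_{\ve\tau}+2j_\ve$, and likewise for the pair $(\ve\gamma,\tau')$. Hence
\[
2(v_{\ve\gamma,\tau'}+v_{\ve\tau}+j_\ve)=d_\tau+d_{\tau'}-\xi_\ve,\qquad\xi_\ve=c_\ve+c_{\ve\gamma}+2j_{\ve\gamma}.
\]
On the circle the characters $c$ and $j$ have the following weights.

\medskip
\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
 & $\sigma$ & $\rho$ & $\bar\sigma$ & $\bar\rho$\\ \hline\hline
$c$ & $-2$ & $0$ & $2$ & $0$\\ \hline
$j$ & $1$ & $1$ & $-1$ & $-1$\\ \hline
\end{tabular}
\end{center}
\medskip

\noindent
So $\xi_\sigma$ has weight $0$, and so does $\xi_\rho$ for either value of $\rho\gamma$. The same follows for $\xi_{\bar\sigma}$ and $\xi_{\bar\rho}$. These four characters form a Galois stable set, hence they are trivial on $\Hg(Z)_\CC$. On this group we also have $d_\tau+d_{\tau'}=2s_{\tau\tau'}$ by Lemma \ref{hodgegroup}. As it is connected, we may divide by $2$.

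\medskip
{\bf (3)} \emph{The equality of step (2) holds on $G$.}

Let $\ell\subset H^1(P)_\CC$ be the line which corresponds to $V'_{\ve\gamma,\tau'}\otimes V'_{\ve\tau}\otimes J_\ve$ under \eqref{second}. This isomorphism is algebraic by Theorem \ref{tensor}, so $G$ acts on $\ell$ by $v_{\ve\gamma,\tau'}+v_{\ve\tau}+j_\ve$. By step (2) there is an $\Hg(Z)_\CC$-equivariant map $H^1(S)_\CC\ra H^1(P)_\CC$ taking the line of weight $s_{\tau\tau'}$ onto $\ell$. Such a map is a complex linear combination of pull-backs by homomorphisms $P\ra S$. It is therefore $G$-equivariant, which proves the assertion.

\medskip
Subtracting the equalities of step (3) for $\tau$ and $\bar\tau$ and using step (1), we obtain \eqref{goal}. Its right hand side is the character $\tau\circ\pi$ of $\widetilde T$. By Lemma \ref{hodgegroup}, $G(Z)$ therefore acts on $H^1(A\times S)$ through $\Hg(A\times S)$. So the pull-back to $Z^n$ of a Hodge class on $(A\times S)^n$ is algebraic by Proposition \ref{tannaka}. Restricting it to $(A\times S)^n\subset Z^n$, we see that the class itself is algebraic.
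\end{proof}

For part (2) we use the main theorem of \cite{O1}, stated also as \cite[Theorem 2.1]{Mi}: \emph{the rational Hodge conjecture holds for every complex abelian variety of CM type.}

\begin{thm}
Let $A_1,\dots,A_n$ be admissible fourfolds, not necessarily distinct, and let $B$ be an abelian variety of CM type. Then the Hodge conjecture holds for $A_1\times\dots\times A_n\times B$.
\end{thm}

\begin{proof}
Let $V_i,V_i',J_i$ be the Hodge structures attached to $A_i$ in section 5.3. We number them so that $V_1,\dots,V_k$ represent the distinct isomorphism classes of rational Hodge structures among the $V_i$. Let $S_i$ be the reflex surface of the admissible fourfold $A_{V_i}$. The product $C$ of $B$ and of all the $A_{V_i'}$, $A_{J_i}$, $S_i$ is of CM type. Put
\[
Z_0=A_{V_1}\times\dots\times A_{V_k}\times C,\qquad Z=Z_0\times A_1\times\dots\times A_n.
\]
It suffices to prove $G(Z)=\Hg(Z)$. By Proposition \ref{factorization} and Theorem \ref{tensor}, the group $G(Z)$ acts faithfully on $H^1(Z_0)$.

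We claim that the derived group of $\Hg(Z_0)$ is $\prod_{i\leq k}\SU(V_i)$. Its Lie algebra surjects onto each of the $\QQ$-simple Lie algebras $\mathfrak{su}(V_i)$, and each of these projections is nonzero on exactly one simple ideal. If the claim were false, two indices $i\neq i'$ would give the same ideal. We would get an isomorphism $\theta:\mathfrak{su}(V_i)\ra\mathfrak{su}(V_{i'})$ of Lie algebras and of Hodge structures.

Now $\mathfrak{su}(V_i)$ is the space of elements of trace zero in $D_{A_i}$. Its centroid is the centre of $D_{A_i}$. The product of two of its elements is $xy=\frac12[x,y]+\frac18\kappa(x,y)$, where $\kappa$ is the Killing form over the centroid. Hence $\theta$ extends to an isomorphism of rings $D_{A_i}\ra D_{A_{i'}}$. It respects the elements $I_1$, because $\mathrm{ad}(I_1)$ is the infinitesimal action of the circle. The field $E$ is determined by the centre of $D$, and $V$ depends only on $(D,I_1)$. So $V_i\cong V_{i'}$, a contradiction.

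Finally let $g\in G(Z)(\CC)$. By \cite{O1} we have $G(C)=\Hg(C)$. After multiplying $g$ by an element of $\Hg(Z)(\CC)$ we may thus assume that it acts trivially on $H^1(C)$, and in particular on each $H^1(S_i)$. Theorem \ref{partone} and Lemma \ref{hodgegroup}, applied to $A_{V_i}$, show that $g$ acts on each $V_i$ through $\SU(V_i)$. By the claim, $g$ agrees on $H^1(Z_0)$ with an element of $\Hg(Z)(\CC)$. By faithfulness it is equal to that element.
\end{proof}

\begin{thebibliography}{9999}

\bibitem[An]{An} Y. Andr\'e: Une introduction aux motifs, Panoramas et Synth\`eses 17, Soc. Math. France (2004).

\bibitem[BS]{BS} S. Bloch, V. Srinivas: Remarks on correspondences and algebraic cycles, Amer. J. Math. 105 (1983), 1235--1253.

\bibitem[De1]{De1} P. Deligne: Travaux de Shimura, S\'eminaire Bourbaki, Exp. 389, Lecture Notes in Math. 244 (1971), 123--165.

\bibitem[De2]{De2} P. Deligne: Th\'eorie de Hodge III, Publ. Math. IH\'ES 44 (1974), 5--77.

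\bibitem[DM]{DM} P. Deligne, G. D. Mostow: Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem[vG]{vG} B. van Geemen: Half twists of Hodge structures of CM-type, J. Math. Soc. Japan 53 (2001), 813--833.

\bibitem[J]{J} U. Jannsen: Motives, numerical equivalence, and semi-simplicity, Invent. Math. 107 (1992), 447--452.

\bibitem[K]{K} V. Kanev: Intermediate Jacobians and Chow groups of threefolds with a pencil of del Pezzo surfaces, Ann. Mat. Pura Appl. 154 (1989), 13--48.

\bibitem[La]{La} W. Landherr: \"Aquivalenz Hermitescher Formen \"uber einem beliebigen algebraischen Zahlk\"orper, Abh. Math. Sem. Univ. Hamburg 11 (1936), 245--248.

\bibitem[Li]{Li} D. Lieberman: Numerical and homological equivalence of algebraic cycles on Hodge manifolds, Amer. J. Math. 90 (1968), 366--374.

\bibitem[Ma]{Ma} E. Markman: Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds, arXiv:2502.03415.

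\bibitem[Mi]{Mi} J. S. Milne: On the Hodge, Tate, and standard conjectures for abelian varieties, arXiv:2612.32557.

\bibitem[MZ1]{MZ1} B. Moonen, Yu. Zarhin: Hodge classes and Tate classes on simple abelian fourfolds, Duke Math. J. 77 (1995), 553--581.

\bibitem[MZ2]{MZ2} B. Moonen, Yu. Zarhin: Hodge classes on abelian varieties of low dimension, Math. Ann. 315 (1999), 711--733.

\bibitem[O1]{O1} OpenAI: The rational Hodge conjecture for CM abelian varieties, preprint (2026), github.com/openai/math.

\bibitem[O2]{O2} OpenAI: Weil classes and Hodge classes on abelian powers, preprint (2026), github.com/openai/math.

\bibitem[Sc]{Sc} C. Schoen: Hodge classes on self-products of a variety with an automorphism, Compositio Math. 65 (1988), 3--32.

\bibitem[Sh]{Sh} G. Shimura: On analytic families of polarized abelian varieties and automorphic functions, Ann. of Math. 78 (1963), 149--192.

\bibitem[SK]{SK} T. Shioda, T. Katsura: On Fermat varieties, T\^ohoku Math. J. 31 (1979), 97--115.

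\bibitem[St]{St} J. Steenbrink: Some remarks about the Hodge conjecture, in: Hodge theory (Sant Cugat, 1985), Lecture Notes in Math. 1246 (1987), 165--175.

\end{thebibliography}

\end{document}
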